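\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage{fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Universality for smooth multimodal maps]{Universality for Smooth Multimodal Maps with Arbitrary Combinatorics}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The small scale geometry of an infinitely renormalizable interval map is expected to depend only on its combinatorics and on the orders of its critical points. For analytic maps this is explained by the exponential convergence of renormalization. For maps which are only smooth, exponential convergence was obtained for unimodal maps with bounded combinatorics. In this paper we prove it for $C^r$ maps, $r>5$, with any number of critical points of any even orders and with no condition on the combinatorics. Moreover, the conjugacy between two such maps is exponentially close to affine, at all scales, on every interval of the $n^{th}$ cycle. In particular, the Hausdorff dimension of the attractor is universal. The main tool is a straightening theorem: a real quasiregular polynomial-like map with dilatation at most $\epsilon|\im F|^s$, $s>4$, is conjugate on the real line to a holomorphic one, by a homeomorphism whose distortion is $O(\epsilon)$. The constant does not depend on the dynamics.
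\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Feigenbaum \cite{Fe} and Coullet and Tresser \cite{CT} found that the attractor at the end of a period doubling cascade has the same fine structure for all smooth maps with a quadratic critical point. They explained this by the dynamics of a renormalization operator. For general combinatorics and several critical points their prediction takes the following form.

\medskip
\noindent Universality conjecture: \emph{If two sufficiently smooth infinitely renormalizable interval maps have the same combinatorics and the same critical orders, then their renormalizations approach each other exponentially fast.}

\medskip
For analytic maps the theory is well developed. Unimodal maps with bounded combinatorics were treated by Sullivan \cite{Su}, McMullen \cite{Mc2} and Lyubich \cite{Ly1}. The bound on the combinatorics was removed by Lyubich \cite{Ly2} for quadratic critical points and by Avila and Lyubich \cite{AL} for all even orders. For analytic multimodal maps see Smania \cite{Sm1}, \cite{Sm2}, who deals with bounded combinatorics, and Clark and Trejo \cite{ClT} and Wang \cite{Wa}, who extend the method of \cite{AL}.

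Less is known for smooth maps. Davie \cite{Da} proved hyperbolicity of the period doubling fixed point among $C^{2+\alpha}$ maps. De Melo and Pinto \cite{MP} proved exponential convergence for quadratic unimodal maps with bounded combinatorics, and hyperbolicity in this case is due to de Faria, de Melo and Pinto \cite{FMP}. For unimodal maps with arbitrary combinatorics, Avila, Martens and de Melo \cite{AMM} showed that the renormalizations accumulate on the closure of the analytic attractor, without a rate. Some smoothness is needed for a rate: Chandramouli, Martens, de Melo and Tresser \cite{CMMT} constructed $C^2$ period doubling maps, with a non-degenerate critical point, for which the convergence is arbitrarily slow. In the parallel theory of critical circle maps, the passage from bounded to arbitrary combinatorics was made for $C^4$ maps by Guarino, Martens and de Melo \cite{GMM}.

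Here we prove the conjecture for all even critical orders. The difficulty is the following. A deep renormalization of a smooth map is exponentially close to an analytic map, but that map has different combinatorics. When the periods are unbounded there is no uniform Lipschitz estimate for one step of renormalization, and with several critical points there are several parameters to correct. We avoid both problems by constructing an analytic map which is \emph{conjugate} to the deep renormalization, by a homeomorphism which is exponentially close to affine at every scale. The construction does not use the combinatorics. Asymptotically holomorphic extensions, from which it starts, were used in renormalization by Guarino and de Melo \cite{GM}. Clark, de Faria and van Strien \cite{CFS} proved a topological straightening theorem for such extensions in the case of bounded combinatorics.

The precise statements require a few definitions.

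\bigskip

A {\it $C^r$ multimodal map} is a $C^r$ map $f$ of a compact interval into itself with the following properties.
\begin{itemize}
\item It has finitely many critical points, all in the interior.
\item Near each critical point $c$ it has the form $f=\phi(\chi^\ell)$. Here $\phi$ and $\chi$ are local $C^r$ diffeomorphisms, $\chi(c)=0$, and $\ell$ is an even integer, the {\it order} of $c$.
\end{itemize}
A compact interval $I$ is {\it periodic} with period $p$ if $f^p(I)\subset I$, $f^p(\partial I)\subset\partial I$, and $I,\dots,f^{p-1}(I)$ have disjoint interiors. The map $f$ is {\it infinitely renormalizable} at the critical point $c$ if the periodic intervals around $c$ have infinitely many periods $p_1<p_2<\cdots$. The combinatorics is {\it bounded} if $\sup p_{n+1}/p_n<\infty$. Let $I^n_0\ni c$ be the maximal periodic interval with period $p_n$, and let $I^n_i$ be the component of $f^{-(p_n-i)}(I^n_0)$ which contains $f^i(c)$. These intervals, indexed modulo $p_n$, form the $n^{th}$ {\it cycle}. The {\it attractor} is the Cantor set
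$$\Lambda_f=\bigcap_n\bigcup_i I^n_i=\omega(c),$$
on which $f$ is a minimal homeomorphism. The $n^{th}$ {\it renormalization} is
$$R^nf=A_n^{-1}\circ f^{p_n}\circ A_n,$$
where $A_n:[-1,1]\to I^n_0$ is the increasing affine bijection.

Two such maps $f$ and $\tilde f$ have the {\it same type} if, for some $n$, their restrictions to the $n^{th}$ cycles are conjugate by a homeomorphism $h$ which is increasing on each interval, sends $c$ to $\tilde c$, and preserves the orders of the critical points. By \cite{MMS} and kneading theory, this is a condition only on the orders of the critical points in the attractors and on the ordering of their orbits. The known result for smooth maps reads as follows, see \cite{MP}.

\begin{thm}(de Melo, Pinto)
Let $f$ and $\tilde f$ be infinitely renormalizable unimodal maps of the form $\phi(x^2)$, with $\phi$ a $C^2$ diffeomorphism. If they have the same bounded combinatorics, then $|R^nf-R^n\tilde f|_0$ tends to zero exponentially fast.
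\end{thm}

In the next three statements, $f$ and $\tilde f$ are infinitely renormalizable $C^r$ multimodal maps of the same type, and $r>5$. There is no restriction on the combinatorics or on the number of critical points.

\begin{thm}\label{main}
For every $r'<r$ there are $C>0$ and $\lambda<1$ such that
$$|R^nf-R^n\tilde f|_{r'}\le C\lambda^n .$$
\end{thm}

When the combinatorics is unbounded, the closeness of $R^nf$ and $R^n\tilde f$ says nothing about the many scales between two consecutive cycles. The second theorem controls all of them. The {\it distortion} of a homeomorphism $h$ on an interval $I$ is
$$
\Delta(h|I)=\sup\left\{\left|\frac{h(x)-h(a)}{h(b)-h(a)}-\frac{x-a}{b-a}\right| \;:\; a<x<b,\ a,b\in I\right\}.
$$

\begin{thm}\label{conj}
There are $C>0$ and $\lambda<1$ such that the conjugacy satisfies
$$\Delta(h|I^n_i)\le C\lambda^n$$
for all large $n$ and all $i$.
\end{thm}

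\begin{cor}\label{dim}
The attractors $\Lambda_f$ and $\Lambda_{\tilde f}$ have the same Hausdorff dimension.
\end{cor}

The last theorem is the tool behind the others. A {\it disc} will be a bounded Jordan domain which is symmetric in $\R$. Let $V$ be a union of discs $V_j$, $j\in\mathbb{Z}/N$, with disjoint closures, and let $U$ be a union of discs $U_j\Subset V_j$. A map $F:U\to V$ is a {\it chain} if
\begin{itemize}
\item each $F:U_j\to V_{j+1}$ is proper, quasiregular, and commutes with $z\mapsto\bar z$,
\item there are compact intervals $I_j\subset U_j$, with $F(I_j)\subset I_{j+1}$, whose union contains all critical values.
\end{itemize}
Its {\it modulus} is the smallest of the moduli of the annuli $V_j\setminus \overline{U}_j$. It is {\it unicritical} if each $U_j$ contains exactly one critical point, and that point lies in $I_j$.

\begin{thm}\label{straight}
Let $s>4$, let $V$ be as above and let $W\subset V$ be compact. There are $\epsilon_0>0$ and $C>0$ with the following property. Suppose that $F:U\to V$ is a chain with $U\subset W$, whose Beltrami coefficient satisfies
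$$|\mu_F(z)|\le\epsilon\,|\im F(z)|^s,\qquad \epsilon\le\epsilon_0 .$$
Then there are a holomorphic chain $g$, with the same degrees and the same modulus, and an increasing homeomorphism $H$ of $\R$ such that
$$H\circ F=g\circ H\ \text{ on } \textstyle\bigcup I_j,\qquad \Delta(H|\R)\le C\epsilon .$$
If $F$ is unicritical, then so is $g$.
\end{thm}

Theorem \ref{straight} is proved in $\S~\ref{mean}$ and $\S~\ref{str}$. The bounds which we take from the literature are stated in $\S~\ref{bounds}$, and in $\S~\ref{approx}$ we apply Theorem \ref{straight} to $R^nf$. The resulting analytic maps are compared in $\S~\ref{hybrid}$ and $\S~\ref{towers}$. Those two sections are close to known analytic results. We give proofs because we need all even orders and an estimate for $\Delta$.

\section{Notation}

\begin{itemize}
\item $\HH$ is the upper half plane and $D(x,t)$ is the round disc with center $x$ and radius $t$. For an open interval $J$ we put $\C_J=(\C\setminus\R)\cup J$.
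\item $|E|$ is the length or the area of $E$. Integrals over plane sets are taken with respect to area. $|\cdot|_r$ is the $C^r$ norm, for real $r\ge0$.
\item A map is {\it symmetric} if it commutes with $z\mapsto \bar z$. Symmetric quasiconformal maps of $\C$ are taken to be increasing on $\R$.
\item A {\it real polynomial-like map} is a holomorphic chain $G$ with $N=1$ and degree at least two, compare \cite{DH}. Its filled Julia set $\KK(G)$ is connected. The {\it return map} of a chain $g$ is $g^N:g^{-N}(V_0)\to V_0$.
\item For a holomorphic map $G$, a Beltrami coefficient $\nu$ and a quadratic differential $q$,
$$G^*\nu=(\nu\circ G)\,\overline{G'}/G',\qquad G^*q=(q\circ G)\,G'^2,\qquad G_*q(w)=\sum_{G(z)=w}\frac{q(z)}{G'(z)^2}.$$
Thus $\int (G^*\nu)\, q=\int\nu\, G_*q$.
\item The constants $C>0$ and $\lambda\in(0,1)$ may change from line to line, and never depend on $n$. We write $a\asymp b$ if $1/C\le a/b\le C$.
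\end{itemize}

The distortion $\Delta$ is unchanged by inversion and by affine changes of coordinates, and it is subadditive under composition. If $\Delta(h|I)\le\delta\le\frac14$, then $h$ is $3$-quasisymmetric. Repeated bisection then gives, for every interval $T\subset I$,
\begin{equation}\label{holder}
\frac{|h(T)|}{|h(I)|}\le4\left(\frac{|T|}{|I|}\right)^{\beta},\qquad \beta=-\log_2\left(\tfrac12+\delta\right).
\end{equation}

\section{Dilatation in the mean}\label{mean}

The maps constructed in the next section need not have uniformly bounded dilatation. Their dilatation will be controlled in the following weaker sense.

\begin{defn}
Let $G$ be a symmetric quasiconformal map of $\C$, with pointwise dilatation $K_G=(1+|\mu_G|)/(1-|\mu_G|)$. Its mean dilatation is
$$A(G)=\sup_\psi\ \frac{\int_\HH K_G|\psi'|^2}{\int_\HH|\psi'|^2},$$
where $\psi$ runs over the univalent functions on $\HH$ whose image has finite area.
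\end{defn}

\begin{lem}\label{meanlem}
There is an absolute constant $C$ such that, if $A(G)\le1+\delta\le2$, then for all $x\in\R$ and $y>0$
\begin{enumerate}
\item[(i)] $\int_{D(x,y)}K_G\le Cy^2$,
\item[(ii)] $\Delta(G|\R)\le C\delta$,
\item[(iii)] $|\im G(x\pm iy)|\le C\,|G(x+2y)-G(x+y)|$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), take $\psi(w)=1/(w-x+iy)$ and use the symmetry.

For (ii), let $a<x<b$ and let $\psi$ map the quadrilateral $(\HH;a,x,b,\infty)$ conformally onto a rectangle. By the length-area inequality \cite[Chapter I]{Ah}, $G$ changes the modulus of this quadrilateral, in either direction, by a factor which is at most the mean of $K_G\circ\psi^{-1}$ over the rectangle. This mean is at most $1+\delta$. The ratio $(x-a)/(b-a)$ is a Lipschitz function of the logarithm of the modulus. This gives (ii).

For (iii), consider the annulus $y<|w-x|<2y$. By the length-area and Cauchy-Schwarz inequalities and by (i), the modulus of its image is at least
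$$\int_y^{2y}\frac{d\rho}{\rho\int_0^{2\pi}K_G(x+\rho e^{it})\,dt}\ \ge\ \frac{y^2}{\int_{D(x,2y)}K_G}\ \ge\ \frac1C .$$
Hence the diameter of $G(D(x,y))$ is at most $C$ times the distance between the two boundary curves of the image. That distance is at most $|G(x+2y)-G(x+y)|$, and $G(D(x,y))$ meets $\R$.
\end{proof}

\section{Straightening on the real line}\label{str}

In this section we prove Theorem \ref{straight}. All constants depend only on $s$, $V$ and $W$. Fix $s'$ with $4<s'<s$. After enlarging $W$ we may assume that each $W_j=W\cap V_j$ is the closure of a disc. Choose discs $X_j$ with $W_j\subset X_j\Subset V_j$, and closed round discs $B_j\subset (X_j\setminus W_j)\cap\HH$.

Let $\sigma_0$ be the standard conformal structure on $\C$. For $n\ge1$ let $\sigma_n$ be $F^*\sigma_{n-1}$ on $U$ and $\sigma_0$ elsewhere. Let $H_n$ be the quasiconformal map which takes $\sigma_n$ to $\sigma_0$, with $H_n(z)=z+O(1/z)$ at infinity. It is symmetric, and $H_0=\id$. The maps $H_n$ are univalent on $\C\setminus W$, and their restrictions to this domain lie in a compact family of univalent maps. In particular $|H_n(z)-z|\le C$ on $\C$. The maps
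$$g_n=H_{n-1}\circ F\circ H_n^{-1}:H_n(U)\to H_{n-1}(V)$$
are holomorphic, proper and symmetric, and their critical values are real.

A {\it half-disc of level $m$} is a component of $H_m(V)\setminus\R$. It is simply connected. Therefore every branch of the inverse of $g_{m+1}\circ\dots\circ g_n$ is defined and univalent on it. The image of such a branch does not meet $\R$.

\begin{lem}\label{koebe}
Let $\Omega\subset H_m(V_j)$ be a half-disc of level $m$ and let $\chi$ be univalent on $\Omega$. Then
\begin{equation}\label{k1}
\int_\Omega|\im w|^{s'}|\chi'|^2\le C\int_{\Omega\setminus H_m(W)}|\chi'|^2 .
\end{equation}
If $A(H_m^{-1})\le2$, and $K_m$ denotes the dilatation of $H_m^{-1}$, then also
\begin{equation}\label{k2}
\int_\Omega|\im w|^{s'}K_m|\chi'|^2\le C\int_{\Omega\setminus H_m(W)}|\chi'|^2 .
\end{equation}
\end{lem}

\begin{proof}
We may assume $\Omega\subset\HH$. Let $w_0$ be the image under $H_m$ of the center of $B_j$. Take a symmetric Riemann map of $H_m(V_j)$ onto the unit disc which sends a real point of $H_m(W_j)$ to $0$. The annulus $H_m(V_j\setminus \overline X_j)$ has a fixed modulus, and the distance between its boundary curves is $\asymp1$. So the Riemann map sends $H_m(X_j)$ into a fixed compact set, and its derivative there is $\asymp1$. It follows that the hyperbolic distance in $\Omega$, with curvature $-1$, satisfies
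$$d(w_0,w)\le\log\frac1{\im w}+C,\qquad w\in\Omega\cap H_m(X_j).$$
The Koebe growth theorem gives
$$|\chi(w)-\chi(w_0)|\le C|\chi'(w_0)|\,e^{2d(w_0,w)}\le C|\chi'(w_0)|\,(\im w)^{-2}.$$
Since $\chi$ is injective, the integral of $|\chi'|^2$ over $H_m(X_j)\cap\{\im w\ge t\}$ is at most $Ct^{-4}|\chi'(w_0)|^2$. We sum over dyadic values of $t$ and use $s'>4$:
$$\int_{\Omega\cap H_m(X_j)}(\im w)^{s'}|\chi'|^2\le C|\chi'(w_0)|^2\le C\int_{H_m(B_j)}|\chi'|^2 .$$
The last inequality holds because $H_m(B_j)$ contains a disc of definite radius around $w_0$. On the rest of $\Omega$ we use that $\im w$ is bounded. This proves \eqref{k1}.

We have $K_m=1$ outside $H_m(W)$. Cover $\Omega\cap H_m(W)$, with bounded overlap, by discs $D(w,\kappa\im w)$, where the constant $\kappa$ is so small that the doubled discs lie in $\Omega$. On each of them $|\chi'|$ and the imaginary part vary by bounded factors, and the mean of $K_m$ is bounded by Lemma \ref{meanlem}(i). So \eqref{k2} follows from \eqref{k1}.
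\end{proof}

The next proposition is the central estimate. The dilatation which orbits pick up at a given time is charged to the set of points which escape at that time, and these sets are disjoint. The induction is similar to the proof of Khas'minskii's lemma in probability.

\begin{prop}\label{meanbound}
If $\epsilon_0$ is small, then $A(H_n^{-1})\le1+C\epsilon$ for all $n$.
\end{prop}

\begin{proof}
By Lemma \ref{meanlem} and \eqref{holder} there is $\delta_0\in(0,1)$ such that $A(H_m^{-1})\le1+\delta_0$ implies
\begin{equation}\label{height}
|\im H_m^{-1}(w)|^s\le C|\im w|^{s'},\qquad w\in H_m(V).
\end{equation}
Assume that $A(H_m^{-1})\le1+\delta_0$ for all $m<n$. We will show that $A(H_n^{-1})\le 1+C\epsilon$, with $C$ independent of $n$. The proposition then follows by induction, provided $C\epsilon_0\le\delta_0$.

Let $1\le m\le n$. On $H_m(U)$ we have $F\circ H_m^{-1}=H_{m-1}^{-1}\circ g_m$. The hypothesis on $\mu_F$ and \eqref{height} give, almost everywhere on this set,
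$$K_m(w)\le\left(1+C\epsilon|\im g_m(w)|^{s'}\right)K_{m-1}(g_m(w)).$$
Put $w_n=w$, and put $w_{m-1}=g_m(w_m)$ as long as $m\ge1$ and $w_m\in H_m(U)$. At the last index $m$ which is reached we have $K_m(w_m)=1$. Hence
$$K_n(w)-1\le C\epsilon\sum_{m<n}|\im w_m|^{s'}K_m(w_m),$$
where the sum is over the indices which are reached.

Let $\psi$ be univalent on $\HH$. We multiply by $|\psi'|^2$, integrate, and change variables:
$$\int_\HH(K_n-1)|\psi'|^2\le C\epsilon\sum_{m<n}\sum_{\Omega,\varphi}\int_\Omega|\im w|^{s'}K_m|(\psi\circ\varphi)'|^2 .$$
Here $\Omega$ runs over the half-discs of level $m$, and $\varphi:\Omega\to\HH$ over the inverse branches of $g_{m+1}\circ\dots\circ g_n$ with image in $\HH$. The function $\psi\circ\varphi$ is univalent. By \eqref{k2}, the right hand side is at most
$$C\epsilon\sum_{m<n}\sum_{\Omega,\varphi}\int_{\varphi(\Omega\setminus H_m(W))}|\psi'|^2 .$$
For a point of $\varphi(\Omega\setminus H_m(W))$ the last index which is reached is $m$. So these sets are pairwise disjoint, and the sum is at most $\int_\HH|\psi'|^2$.
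\end{proof}

\begin{lem}\label{regular}
The maps $k_n=H_{n-1}\circ H_n^{-1}$ converge uniformly to the identity.
\end{lem}

\begin{proof}
Let $D$ be a round disc centered at $0$ which contains $\overline V$. By Proposition \ref{meanbound} and Lemma \ref{meanlem}(i),
$$\int_D\|DH_n\|^2=\int_{H_n(D)}K_n\le C .$$
By a theorem of M\"uller \cite{Mu}, if a bounded sequence in $W^{1,2}(D,\R^2)$ has non-negative Jacobians, then these Jacobians are bounded in $L\log L$ on compact subsets of $D$. So the Jacobians of the maps $H_n$ are uniformly integrable on $V$. The sets $E_n=F^{-n}(V\setminus W)$ are pairwise disjoint. Thus $|E_n|\to0$, and consequently $|H_n(E_n)|\to0$.

The structures $\sigma_n$ and $\sigma_{n-1}$ agree outside $F^{-n}(V)$. On this set they are the pull-backs of $F^*\sigma_0$ and $\sigma_0$ by $F^{n-1}$. So $\mu_{k_n}$ vanishes outside the domain of $g_1\circ\dots\circ g_n=F^n\circ H_n^{-1}$, and on this domain
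$$|\mu_{k_n}|\le\epsilon\,|\im (g_1\circ\dots\circ g_n)|^s .$$
We apply \eqref{k1}, with $m=0$, to the inverse branches of $g_1\circ\dots\circ g_n$ and add the results:
$$\int|\mu_{k_n}|\le C\,|H_n(E_n)|\to0 .$$
The maps $k_n$ are uniformly quasiconformal, conformal outside a fixed disc, and of the form $z+O(1/z)$. Hence they converge to the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{straight}]
By Proposition \ref{meanbound} and Lemma \ref{meanlem}(ii), $\Delta(H_n|\R)\le C\epsilon$. The maps $H_n$ are also uniformly quasiconformal on the domain $\C\setminus F^{-1}(\overline U)$, which contains $\partial U$ and $\partial V$. Along a subsequence they converge, both on $\R$ and on this domain, to an embedding $H$. By Lemma \ref{regular} the maps $H_{n-1}$ have the same limit.

Let $\hat U_j$ and $\hat V_j$ be the discs bounded by $H(\partial U_j)$ and $H(\partial V_j)$. Along a further subsequence $g_n$ converges on $\bigcup \hat U_j$ to a holomorphic map $g$. It equals $H\circ F\circ H^{-1}$ on the intervals $H(I_j)$ and near the curves $\partial\hat U_j$. So $g:\hat U_j\to\hat V_{j+1}$ is proper and has the same degree as $F|U_j$. By Hurwitz's theorem its critical points are the limits of those of $g_n$. Therefore $g$ is a chain, and it is unicritical if $F$ is. The modulus is unchanged because $H$ is conformal outside $\overline U$. Finally, $\Delta(H|\R)\le C\epsilon$.
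\end{proof}

\section{A priori bounds}\label{bounds}

Let $f$ be an infinitely renormalizable $C^r$ multimodal map, $r\ge3$. For large $n$ the critical points in the $n^{th}$ cycle are those in $\Lambda_f$. Let $N$ be their number. They lie in different intervals
$$I^n_{i_0},\dots,I^n_{i_{N-1}},\qquad 0=i_0<i_1<\dots<i_N=p_n,$$
which we call {\it critical}. Let $\ell_j$ be the order of the critical point in $I^n_{i_j}$. The numbers $i_j$ and the ordering of the $\ell_j$ depend on $n$.

We use the following real bounds, which hold for any combinatorics. See \cite{Su}, \cite{MS} for unimodal maps and \cite{MMS}, \cite{Sh2}, \cite{SV} for multimodal maps.

\begin{thm}(Real bounds)\label{real}
There are $\xi>0$, $\theta<1$ and $C>0$ such that for all large $n$
\begin{enumerate}
\item[(i)] $|I^{n+2}_i|\le\theta|I^n_i|$ for all $i$,
\item[(ii)] for $i_j<i\le i_{j+1}$ there is an open interval $J_i\supset I^n_i$ which $f^{i_{j+1}-i}$ maps diffeomorphically onto the interval concentric with $I^n_{i_{j+1}}$ and $1+\xi$ times as long, with derivative varying by a factor of at most $C$,
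\item[(iii)] every periodic orbit in the $n^{th}$ cycle has a multiplier of absolute value at least $1+\xi$.
\end{enumerate}
\end{thm}

By (ii), $|J_i|\le C|I^n_i|$. Together with (i) this gives
\begin{equation}\label{squares}
\sum_{i=1}^{p_n}|J_i|^2\le C\lambda^n .
\end{equation}

The complex bounds for multimodal maps with arbitrary combinatorics are due to Shen \cite{Sh2} and to Clark, van Strien and Trejo \cite{CST}.

\begin{thm}(Complex bounds)\label{complex}
\begin{enumerate}
\item[(i)] Every limit of a subsequence of $R^nf$ extends to a real polynomial-like map, with interval $[-1,1]$.
\item[(ii)] If $f$ is analytic, there is $m>0$ such that for all large $n$ the $p_n^{th}$ iterate of the holomorphic extension of $f$ restricts to a real polynomial-like map, with interval $I^n_0$ and modulus at least $m$.
\end{enumerate}
\end{thm}

We also use two standard facts about polynomial-like maps with connected Julia set, given degree, and modulus bounded below, see \cite{Mc1}, \cite{Mc2}. Up to affine conjugacy they form a compact family. They can be restricted to uniform quasidiscs, with diameter comparable to that of the filled Julia set, so that the modulus stays bounded below. We call this a {\it standard restriction}.

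\begin{lem}\label{trace}
Let $G$ be a real polynomial-like map with interval $I$. Suppose that both endpoints of $I$ are non-critical and are mapped to one of them, $b$, which is repelling. Then $\KK(G)\cap\R=I$.
\end{lem}

\begin{proof}
The set $\KK(G)$ is connected, full and symmetric, so it meets $\R$ in an interval. Suppose that $(\KK(G)\cap\R)\setminus I$ has a component $T$ adjacent to $b$. There are no critical values in $T$, so $G$ is an increasing map of $T$ into itself. The fixed point in $T$ which is nearest to $b$ is attracting or parabolic. It must attract a critical orbit, but all critical orbits end up in $I$. So there is no such $T$. A component adjacent to the other endpoint would be mapped to one adjacent to $b$.
\end{proof}

\begin{defn}
A unicritical holomorphic chain $g$ is solenoidal if its critical points have even orders, $g(\partial I_j)\subset\partial I_{j+1}$, its return map is infinitely renormalizable on $I_0$ at the critical point $c$ of $g|U_0$, and all critical points of $g$ belong to the $\omega$-limit set $\Lambda$ of $c$.
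\end{defn}

All cycles of a solenoidal chain are repelling, and its filled Julia set has empty interior, because the critical orbits lie in a minimal Cantor set in $\R$ on which $g$ is an odometer. We write $I^n_i$ for the intervals of its $n^{th}$ cycle under $g$.

\begin{defn}\label{deftower}
A $B$-tower is a sequence of real polynomial-like maps $G_k:V_k\to V'_k$, $k\ge0$, of the same degree $d$, with intervals $I_0\supset I_1\supset\cdots$, which has the following properties. Here $U_k=G_k^{-1}(V_k)$.
\begin{enumerate}
\item[(T1)] $V_k$ is a $B$-quasidisc, $\diam V_k'\le B|I_k|$, and $\md(V_k'\setminus\overline V_k)\ge1/B$.
\item[(T2)] $G_{k+1}=G_k^{P_k}$ with $P_k\ge2$, and $G_k^i(V_{k+1})\subset U_k$ for $0\le i\le P_k$.
\item[(T3)] $|I_{k+l}|\le B\,2^{-l/B}|I_k|$.
\end{enumerate}
\end{defn}

No bound on the numbers $P_k$ is required.

\begin{lem}\label{tower}
Let $g$ be a solenoidal chain. For large $n$ the first return map to $I^n_0$ has a real polynomial-like extension $\mathbf g_n:V_n\to V'_n$ which satisfies (T1), and such that the pull-back of $V_n'$ along the cycle to $I^n_i$ has diameter at most $C|I^n_i|$. The constants do not depend on $n$. Consequently there are $l$ and $B$ such that $(\mathbf g_{n+kl})_{k\ge0}$ is a $B$-tower for every large $n$.
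\end{lem}

\begin{proof}
Apply Theorem \ref{complex}(ii) to the return map of $g$, and take a standard restriction $U\to V$. Let $U^i\Subset V^i$ be the pull-backs of $U\Subset V$ to $I^n_i$. The return map $U^i\to V^i$ is polynomial-like. Let $\KK^i$ be its filled Julia set. The modulus of $V^i\setminus\overline {U^i}$ is bounded below and that of $V^i\setminus\KK^i$ is bounded above. By the Koebe theorem, $\diam U^i\le C\diam\KK^i$.

We also have $\diam\KK^i\le C|I^n_i|$. Otherwise, since $I^n_i$ is invariant and contains a critical point of the return map, a limit of these maps would have a superattracting fixed point. Then $g$ would have an attracting cycle.

Now restrict the map $U\to V$ to the preimage of $U$, and let $\mathbf g_n$ be a standard restriction of the result. The last assertion follows from Theorem \ref{real}(i), since $\mathbf g_n^{-1}(V_n)$ contains the $|I^n_0|/C$-neighborhood of $I^n_0$.
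\end{proof}

\section{Approximation of $R^nf$ by a holomorphic map}\label{approx}

Let $f$ be an infinitely renormalizable $C^r$ multimodal map with $r>5$. In this section we assume, as we may after a $C^r$ change of coordinate, that $f(x)=\phi((x-c)^\ell)$ near each critical point $c$. Then the critical intervals are symmetric around their critical points. Rescale each of them to $[-1,1]$ and let $f_j$ be the rescaled map $f^{i_{j+1}-i_j}|I^n_{i_j}$. Then
$$R^nf=f_{N-1}\circ\dots\circ f_0,\qquad f_j(x)=\Psi_j^{-1}(x^{\ell_j}).$$
By Theorem \ref{real}(ii), $\Psi_j$ is a diffeomorphism of $J=(-1-\xi,1+\xi)$ onto its image, and its derivative varies by a bounded factor. Since $\Psi_j([-1,1])\supset[0,1]$, we have $|f_j'|\le C$. The product of the numbers $|f_j'(\pm1)|$ is the multiplier of the fixed endpoint, which exceeds one. Hence $|\Psi_j'|\asymp1$.

We now delete the diffeomorphic factors from $\Psi_j$ and keep the roots. This idea goes back to Sullivan \cite{Su}. We follow the form which it has in \cite{AMM} and \cite{CMMT}, where the factors are removed one at a time by means of the Sandwich Lemma of Martens \cite{M}. Here the estimate is needed in the $C^r$ norm.

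\begin{prop}\label{epstein}
For large $n$ we have $\Psi_j=E_j\circ k_j$, where $E_j$ is symmetric and univalent on $\C_J$, and $k_j$ is a diffeomorphism of $J$ such that
$$|k_j-\id|_r\le C\lambda^n\quad\text{on } [-1-\xi/2,\,1+\xi/2].$$
The maps $R^nf$, and the rescaled diffeomorphisms $f^{i_{j+1}-i}|I^n_i$ with $i_j<i\le i_{j+1}$, are bounded in $C^r$.
\end{prop}

\begin{proof}
Up to affine maps, $\Psi_j$ is a composition of maps of two kinds. The first are roots $y\mapsto y^{1/\ell}$, on intervals which do not contain $0$. The second are diffeomorphisms with bounded $C^r$ norm and derivative $\asymp1$, restricted to intervals of length $\asymp|J_i|$, one for each $i$. Rescale a map of the second kind to an increasing diffeomorphism of $[0,1]$. It has the form $x+ax(1-x)+O(|J_i|^2)$ in $C^r$, with $a=O(|J_i|)$. So it equals $M\circ(\id+u)$, where $M$ is a M\"obius map of $[0,1]$ onto itself, $u(0)=u(1)=0$ and $|u|_r\le C|J_i|^2$.

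On each interval $(a,b)$ in the composition use the coordinate $t=\pm\log\frac{x-a}{b-x}$, with the signs chosen so that all maps are increasing. It identifies $\C_{(a,b)}$ with the strip $|\im t|<\pi$. The roots and the M\"obius maps become elements of the semigroup $\mathcal S$ of univalent self-maps of this strip which are real and increasing on $\R$. For $k\ge1$, the $k^{th}$ derivatives of the elements of $\mathcal S$ are uniformly bounded on $\R$. The map $\id+u$ becomes
$$t\mapsto t+\log\left(1+\frac{u(x)}{x}\right)-\log\left(1-\frac{u(x)}{1-x}\right),$$
which differs from the identity by at most $C|u|_r$ in $C^r(\R)$. In these coordinates, therefore, $\Psi_j$ is a composition
$$e_m\circ b_m\circ\dots\circ e_1\circ b_1,\qquad e_l\in\mathcal S,\quad |b_l-\id|_r=\delta_l,$$
and $\sum\delta_l\le C\lambda^n$ by \eqref{squares}.

Put $\Phi_0=\id$, $\Phi_i=e_i\circ b_i\circ\Phi_{i-1}$ and $e_{i,l}=e_i\circ\dots\circ e_l\in\mathcal S$. Then
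$$\Phi_i-e_{i,1}=\sum_{l=1}^i\left(e_{i,l}\circ b_l-e_{i,l}\right)\circ\Phi_{l-1},\qquad |e_{i,l}\circ b_l-e_{i,l}|_r\le C\delta_l .$$
If $|\Phi_l-e_{l,1}|_r\le1$ for all $l<i$, then the derivatives $\Phi'_l$ are bounded in $C^{r-1}$, and the identity gives $|\Phi_i-e_{i,1}|_r\le C\lambda^n$. For large $n$ this holds for all $i$, by induction.

Since $\Psi_j'$ varies by a bounded factor, $\Phi_m'\asymp1$ on $\R$. Then also $e_{m,1}'\asymp1$, and $|e_{m,1}^{-1}\circ\Phi_m-\id|_r\le C\lambda^n$. Let $E_j$ and $k_j$ be the maps $e_{m,1}$ and $e_{m,1}^{-1}\circ\Phi_m$ in the original coordinates. The last assertion follows from the bounds on the maps $\Phi_i$ and Theorem \ref{real}(ii).
\end{proof}

\begin{prop}\label{model}
There are $m>0$, $C>0$ and $\lambda<1$ such that the following holds for all large $n$. There is a solenoidal chain $g^{(n)}$, with modulus at least $m$ and orders $\ell_0,\dots,\ell_{N-1}$, whose restriction to its intervals is conjugate to $(f_0,\dots,f_{N-1})$ by increasing homeomorphisms with distortion at most $C\lambda^n$.
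\end{prop}

\begin{proof}
Let $\lambda$ be as in Proposition \ref{epstein}. It suffices to show that every sequence of values of $n$ tending to infinity has a subsequence along which $m$ and $C$ can be chosen uniformly. So we may assume that the $\ell_j$ are constant and that $E_j$ converges on $\C_J$ to a symmetric univalent map $E_j^*$. For a disc $D\Subset\C_J$ which contains $[-1,1]$ put
$$\mathcal P_j(D)=\{z\;:\;z^{\ell_j}\in E_j^*(D)\}.$$
This is again a disc which contains $[-1,1]$. If $\overline D\cap\R$ is close to $[-1,1]$, then so is $\overline{\mathcal P_j(D)}\cap\R$, because $E_j^*$ takes non-real points to non-real points.

\smallskip\noindent
Step 1: the domains. By Theorem \ref{complex}(i), the limit of $R^nf$ has a real polynomial-like extension $U^*\to V^*$. By Theorem \ref{real}(iii) and Lemma \ref{trace}, its filled Julia set meets $\R$ in $[-1,1]$. After replacing $V^*$ by an iterated preimage, we may assume that $\overline{V^*}\cap\R$ is as close to $[-1,1]$ as we wish. Then $\mathcal P_0\cdots\mathcal P_{N-1}(V^*)$ is defined. Like $U^*$, it is the domain of a proper map onto $V^*$ which extends the limit of $R^nf$. So it equals $U^*$, and is compactly contained in $V^*$.

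Put $V_N=V_0=V^*$. For $j=N-1,\dots,1$ let $V_j$ be a disc slightly larger than $\mathcal P_j(V_{j+1})$. Then $\mathcal P_j(V_{j+1})\Subset V_j$ for all $j$, including $j=0$. We may assume that $\overline V_j\cap\R$ lies in $J'=(-1-\xi/4,1+\xi/4)$.

\smallskip\noindent
Step 2: the extension. Fix a non-integer $s$ with $4<s<r-1$. Multiply $k_j-\id$ by a fixed smooth function which equals one on $J'$ and is supported in $(-1-\xi/2,1+\xi/2)$. By Whitney's extension theorem, see also \cite{Dy}, the product has a symmetric extension $u_j$ to $\C$ with
$$|u_j|_1\le C\lambda^n,\qquad|\bar\partial u_j(z)|\le C\lambda^n|\im z|^s .$$
For large $n$ the map $\hat k_j=\id+u_j$ is a symmetric diffeomorphism of $\C$ which preserves $\C_J$. Define
$$U_j=\{z\;:\;z^{\ell_j}\in E_j(\hat k_j(V_{j+1}))\},\qquad F_j(z)=\hat k_j^{-1}\circ E_j^{-1}(z^{\ell_j}).$$
Then $F_j:U_j\to V_{j+1}$ is proper, extends $f_j$, has the single critical point $0$, and satisfies $|\mu_{F_j}|\le C\lambda^n|\im F_j|^s$. For large $n$ the disc $U_j$ lies in a fixed compact subset of $V_j$.

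Translate the discs $V_j$ along $\R$ so that their closures are disjoint. The maps $F_j$ now form a unicritical chain, and Theorem \ref{straight} applies with $\epsilon=C\lambda^n$. The holomorphic chain which it gives is solenoidal, because it is conjugate to $(f_j)$ on its intervals.
\end{proof}

\section{Hybrid equivalence}\label{hybrid}

We use the following case of the quasisymmetric rigidity theorem of Clark and van Strien \cite{CS}.

\begin{thm}(Clark, van Strien)\label{qs}
Suppose that two real analytic interval maps, all of whose periodic orbits are repelling, are conjugate by a homeomorphism which matches their critical points and preserves the orders. Then the conjugacy is quasisymmetric.
\end{thm}

The constant in this theorem depends on the maps. The next lemma allows us to make it uniform. Its proof is McMullen's argument \cite{Mc1}. See also Shen \cite{Sh1}.

\begin{lem}\label{nofield}
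Let $g$ be a solenoidal chain. Every $g$-invariant Beltrami coefficient vanishes almost everywhere on the filled Julia set $\KK$ of $g$.
\end{lem}

\begin{proof}
Step 1. Let $\mathbf g_n:V_n\to V_n'$ be given by Lemma \ref{tower}. We claim that for infinitely many $n$
\begin{equation}\label{unbranched}
\mathbf g_n^{-8}(V_n')\cap\Lambda\subset I^n_0 .
\end{equation}
Write $p_n$ for the period of the $n^{th}$ cycle. Its endpoints are mapped by $g^{p_n}$ onto a single periodic orbit. This orbit has period $p_n$ if the intervals of the cycle are disjoint. If two of them touch, then it has period $p_n/2$, and $p_n=2p_{n-1}$. If the $n^{th}$ cycle is disjoint for infinitely many $n$, take such an $n$ and put $n'=n$. Otherwise take any large $n$ and put $n'=n+2$. In both cases $p_{n'}\le4p_n$, and no interval $I^{n'}_i\not\subset I^n_0$ meets $I^n_0$. In the second case this is because its endpoints land on an orbit of period $2p_n$.

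Suppose that \eqref{unbranched} fails. Then the interval $\mathbf g_n^{-8}(V_n')\cap\R$ contains an endpoint $a\notin I^n_0$ of some $I^{n'}_i$. We have $\mathbf g_n^8(a)=\mathbf g_n^4(a)$, so $a\in\KK(\mathbf g_n)$. This contradicts Lemma \ref{trace}.

\smallskip\noindent
Step 2. Suppose that $\mu$ is invariant and does not vanish almost everywhere on $\KK$. The orbit of almost every point of $\KK$ tends to $\Lambda$, see \cite{Mc1}. Choose such a point $x$, whose orbit avoids $\R$, at which $\mu$ is approximately continuous and non-zero.

Take $n$ as in \eqref{unbranched} and let $p=p_n$. Let $U^i\Subset V^i$, $0\le i\le p$, be the pull-backs along the cycle of $U^p=\mathbf g_n^{-9}(V_n')$ and $V^p=\mathbf g_n^{-8}(V_n')$. Then $V^i\cap\Lambda\subset I^n_i$ and $U^0\subset U^p$. Let $t$ be the first time at which $g^t(x)$ lies in some $U^i$, $1\le i\le p$. By Lemma \ref{tower}, $t\to\infty$ as $n\to\infty$.

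The component of $g^{-1}(V^i)$ which contains $g^{t-1}(x)$ does not meet $\Lambda$. Otherwise it would be $V^{i-1}$, and $g^{t-1}(x)$ would lie in $U^{i-1}$. Since $\Lambda$ is invariant and contains the critical points, $g^t$ has a univalent inverse branch $\varphi_n$ on $V^i$ with $x\in\varphi_n(U^i)$. The sets $\varphi_n(U^i)$ shrink to $x$. Otherwise, by the Koebe theorem, all iterates of $g$ would be defined on a neighborhood of $x$.

Rescale $V^i$ to unit size, rescale the image of $\varphi_n$, and pass to a subsequence. Then $g^p:U^i\to V^i$ converges to a polynomial-like map and $\varphi_n$ converges to a univalent map $\varphi$. The coefficient $\mu$ converges in measure to $\mu(x)\overline{\varphi'}/\varphi'$. So this continuous non-vanishing coefficient is invariant under the limit map. That is impossible near a critical point.
\end{proof}

\begin{prop}\label{hyb}
Let $G$ and $\tilde G$ be the return maps of two solenoidal chains with the same orders. Suppose that the chains are conjugate on their intervals by an increasing homeomorphism $h$, and that $G$ and $\tilde G$ have modulus at least $m$. Then $h|I_0$ extends to a symmetric $K$-quasiconformal map $H$ of $\C$ which conjugates $G$ to $\tilde G$ on the $|I_0|/K$-neighborhood of $\KK(G)$, and $\mu_H=0$ almost everywhere on $\KK(G)$. The constant $K$ depends only on $m$ and on the degree.
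\end{prop}

\begin{proof}
This is Sullivan's pull-back argument, see \cite[Chapter VI]{MS}. Take standard restrictions $G:U\to V$ and $\tilde G:\tilde U\to\tilde V$. There is a symmetric $K$-quasiconformal map from $\C\setminus U$ onto $\C\setminus\tilde U$ which is a conjugacy on $\partial U$, with $K$ as stated. By Theorem \ref{qs} it extends to a symmetric quasiconformal map of $\C$ which equals $h$ on $I_0$.

Each factor of the chains has a single critical value, and $h$ matches these values. So the extension can be lifted through the factors, one after another, to a symmetric map $U\to\tilde U$ which equals $h$ on $I_0$ and agrees with the given map on $\partial U$. We repeat this and pass to a limit. The limit $H$ is a quasiconformal conjugacy on $U$, and its dilatation outside $\KK(G)$ is at most $K$. On $\KK(G)$ its Beltrami coefficient is $G$-invariant, and pulling it back along the chain makes it invariant under the chain. So it vanishes there, by Lemma \ref{nofield}.
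\end{proof}

\section{Contraction in towers}\label{towers}

Fix $B$ and $d$. Let $(G_k)$ be a $B$-tower of degree $d$ and put $\KK_k=\KK(G_k)$. A bounded Beltrami coefficient $\nu$ on $\C$ is {\it admissible at level $k$} if $G_k^*\nu=\nu$ on $U_k$ and $\nu=0$ on $\KK_k$. By (T2) it is then admissible at every level $k'>k$, and invariant under $G_{k'}$ on all of $V_{k'}$.

\begin{thm}\label{contraction}
Let $H$ be a symmetric $K$-quasiconformal map of $\C$ such that $\mu_H$ is admissible at level $0$. Then
$$\Delta(H|I_k)\le C\lambda^k,$$
where $C$ and $\lambda<1$ depend only on $B$, $d$ and $K$.
\end{thm}

This is a form of the exponential contraction along hybrid classes of \cite{Mc2}, \cite{Ly2}, \cite{AL}, \cite{Wa}. The proof below combines the duality with quadratic differentials, which Sullivan \cite{Su} introduced in this subject, with McMullen's use of univalent line fields \cite{Mc2}.

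\begin{lem}\label{decay}
For every $\eta>0$ there is $L\ge1$, depending only on $\eta$, $B$ and $d$, with the following property. If $q$ is holomorphic on $\C\setminus I_L$ with $\int|q|\le1$, and $\nu$ is admissible at level $0$ with $|\nu|\le1$, then $|\int\nu q|\le\eta$.
\end{lem}

\begin{proof}
For $k\le L$ put
$$Q_k=\sum_{j\ge0}(G_k^j)_*q\quad\text{on }V_k'\setminus\KK_k .$$
Call a set {\it wandering} if every $G_k$-orbit meets it at most once. On a wandering set the $L^1$ norms of the terms add up to at most one. So $Q_k$ is holomorphic, with uniform local bounds in $L^1$. Let $q_k$ be equal to $Q_k$ on $V_k\setminus U_k$, to $q$ outside $V_k$, and to $0$ on $U_k$. If $\nu$ is admissible at level $k$, then $\int\nu q=\int\nu q_k$. Such a $\nu$ can be prescribed freely outside $U_k$. Hence
$$a_k:=\int|q_k|=\max\left\{\Big|\int\nu q\Big|\;:\;\nu\text{ admissible at level }k,\ |\nu|\le1\right\},$$
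and $a_0\le a_1\le\dots\le a_L\le1$.

Suppose that the lemma is false. Then there is a sequence of towers and differentials with $L\to\infty$ and $a_0\ge\eta$. All limits below are taken along subsequences of this sequence. We can choose $k<k'\le L/2$ with
$$k'-k\to\infty,\qquad \delta:=a_{k'}-a_k\to0 .$$
Let $\nu$ be admissible at level $k$, with $|\nu|\le 1$ and $\nu q_k=|q_k|$. Then
\begin{equation}\label{defect}
\int\left(|q_{k'}|-\re(\nu q_{k'})\right)=\delta,
\end{equation}
and the integrand is non-negative. Since $q$ is integrable, it is $O(z^{-3})$ at infinity, and the integral of $|q|$ outside the $t$-neighborhood of $I_L$ is at most $C|I_L|/t$. By (T3), $\int_{\C\setminus V_{k'}}|q|\to0$.

\smallskip\noindent
Step 1: there is almost no cancellation. Write $G_{k'}=G_k^P$ and $Z=\bigcup_{0\le i\le P}G_k^i(U_{k'})$. By (T2), the points of $Z$ stay in $U_k$ for at least $k'-k$ iterates of $G_k$. Cut each orbit at the moment when it leaves $U_{k'}$ under $G_{k'}$. This shows that
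$$Q_k=\sum_{j\ge0}(G_k^j)_*q_{k'}\quad\text{on }V_k\setminus(\KK_k\cup Z).$$
Let $E$ be a wandering subset of $V_k\setminus(\KK_k\cup Z)$ and put $\hat E=\bigcup_{j\ge0} G_k^{-j}(E)$. Then
\begin{equation}\label{three}
\re\int_{\hat E}\nu q_{k'}=\re\int_E\nu Q_k\ \le\ \int_E|Q_k|\ \le\ \int_{\hat E}|q_{k'}| .
\end{equation}
By \eqref{defect}, these numbers differ by at most $\delta$.

\smallskip\noindent
Step 2: the limit. Rescale $I_k$ to $[-1,1]$. By (T1) we may assume that $G_k$ converges to a polynomial-like map $G:V\to V'$ with connected filled Julia set $\KK\supset[-1,1]$, and that $Q_k$ converges locally uniformly on $V'\setminus\KK$ to some $Q$. Put $U=G^{-1}(V)$. Each compact subset of $V\setminus\KK$ is eventually disjoint from $\KK_k\cup Z$. We have $\int_{V\setminus U}|Q|=\lim a_k\ge\eta$, so $Q\not\equiv0$. Since $Q_k-(G_k)_*Q_k=q$, we also have $G_*Q=Q$.

Apply \eqref{three} to $E=U_k\setminus G_k^{-1}(U_k)$, on which $\nu\, G_k^*Q_k=|G_k^*Q_k|$. In the limit, the meromorphic function $G^*Q/Q$ is positive almost everywhere on an open set, so it is constant. As $G_*G^*Q=d\cdot Q$ and $G_*Q=Q$, the constant is $d$:
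\begin{equation}\label{eigen}
G^*Q=d\cdot Q\quad\text{on }U\setminus\KK .
\end{equation}

\smallskip\noindent
Step 3: $Q$ has no zeros in $V\setminus\KK$. Suppose that it has one. Let $D$ be a round disc centered at the zero, so small that the disc $3D$ is wandering for $G$ and compactly contained in $V\setminus\KK$. The set $\hat D$ is the disjoint union of the {\it tiles} $\varphi(D)$, where $\varphi$ runs over the inverse branches of the iterates of $G_k$. These branches are univalent on $2D$. By \eqref{three}, $\nu$ converges in measure on $D$ to $\overline Q/|Q|$, and
\begin{equation}\label{mass}
\lim\re\int_{\hat D}\nu q_{k'}=\lim\int_{\hat D}|q_{k'}|=\int_D|Q|>0 .
\end{equation}
The normalized univalent functions on $2D$ form a compact family. For none of them is $\varphi'^2$ a constant multiple of $Q$, since $Q$ has a zero. Hence there is $\tau<1$ such that, far enough in the sequence, every tile satisfies
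\begin{equation}\label{tile}
\Big|\int_{\varphi(D)}\nu\Big|=\Big|\int_D\nu\,\varphi'^2\Big|\le\tau\int_D|\varphi'|^2=\tau\,|\varphi(D)| .
\end{equation}

We claim that the largest integral of $|q_{k'}|$ over a single tile tends to zero. Fix $n$. The tiles of generation less than $n$ are eventually disjoint from $V_{k'}$, so their integrals tend to zero. Any other tile lies in $\widehat{D'}$ for some component $D'$ of $G_k^{-n}(D)$. By \eqref{three} and \eqref{eigen}, the integral of $|q_{k'}|$ over $\widehat{D'}$ tends to $d^{-n}\int_D|Q|$. Since $n$ is arbitrary, the claim follows.

Now rescale $I_{k'}$ to $[-1,1]$. As in Step 2, we may assume that $q_{k'}$ converges in $L^1(\C)$. Given $\gamma>0$, choose a continuous function $u$ with compact support such that eventually $\int|q_{k'}-u|\le\gamma$. Then choose $\rho>0$ so small that replacing $u$ by one of its values on each tile of diameter less than $\rho$ changes it by at most $\gamma$ in $L^1$. The tiles are disjoint and have bounded shape. So only a bounded number of the larger tiles meet the support of $u$, and by the claim their contribution tends to zero. Applying \eqref{tile} to the small tiles we find
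$$\re\int_{\hat D}\nu q_{k'}\le\tau\int_{\hat D}|q_{k'}|+4\gamma+o(1).$$
For small $\gamma$ this contradicts \eqref{mass}.

\smallskip\noindent
Step 4: the contradiction. Let $w$ be the winding number of $Q$ along a core curve of the annulus $V\setminus\KK$. The winding number of $G'$ is $d-1$. So \eqref{eigen} gives $dw+2(d-1)=w$, that is, $w=-2$. Therefore $\omega=\sqrt Q\,dz$ is single valued, and $G^*\omega=\kappa\,\omega$ with $\kappa=\pm\sqrt d$. The period of $G^*\omega$ is $d$ times that of $\omega$, so both periods vanish. Thus $\omega$ has a primitive $v$, and after adding a constant we have $v\circ G=\kappa v$. Then $v(z)\to0$ as $z\to\KK$. By Rad\'o's theorem $v$ extends holomorphically by zero to the continuum $\KK$. So $v\equiv0$, which contradicts $Q\not\equiv0$.
\end{proof}

A {\it quasiconformal vector field} is a continuous function $\alpha$ on $\C$ with $\bar\partial\alpha\in L^\infty$ and $\alpha=o(|z|^2)$ at infinity. If $\alpha(\pm1)=0$, then
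\begin{equation}\label{cauchy}
\alpha(x)=-\frac1\pi\int\bar\partial\alpha(z)\,\frac{x^2-1}{(z-x)(z^2-1)},
\end{equation}
and the $L^1$ norm of the kernel is bounded for $x$ in a bounded set. Let $N_k(\alpha)$ be the infimum of $\|\bar\partial\alpha'\|_\infty$ over the quasiconformal vector fields $\alpha'$ such that $\alpha'=\alpha$ on $I_k$ and $\bar\partial\alpha'$ is admissible at level $k$. It does not change when an affine function is added to $\alpha$, and $N_{k+1}\le N_k$.

\begin{lem}\label{half}
There is $L$, depending only on $B$ and $d$, such that $N_{k+L}(\alpha)\le\frac12N_k(\alpha)$.
\end{lem}

\begin{proof}
We may assume that $k=0$ and that $\bar\partial\alpha$ is admissible at level $0$, with norm at most one. Take $L$ from Lemma \ref{decay} for a small $\eta$. Rescale $I_L$ to $[-1,1]$, arrange that $\alpha(\pm1)=0$, and drop the index $L$ from $G_L,U_L,V_L,V'_L,\KK_L$. By \eqref{cauchy}, $|\alpha|\le C$ on $V'$ and $|\alpha|\le C\eta$ on $[-1,1]$. Since $\bar\partial\alpha$ is invariant, the function
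$$v=\alpha\circ G-G'\alpha$$
is holomorphic on $V$. It is uniformly bounded away from $\partial V$, and it is $O(\eta)$ on $[-1,1]$. By (T1) and compactness, $|v|\le\eta'$ on a definite neighborhood of $\overline U$, where $\eta'\to0$ as $\eta\to0$.

We now use an infinitesimal pull-back argument, as in \cite{ALM}. Let $\chi$ be a smooth function with bounded gradient which equals one near $\partial U$ and is supported in the neighborhood above, at a definite distance from $\KK$ and from $\partial V$. Put $\beta=-\chi v/G'$. Then $|\bar\partial\beta|\le C\eta'$. Let $\alpha_0$ be any quasiconformal vector field which equals $\beta$ outside $U$ and $\alpha$ near $\KK$. Define
$$\alpha_{n+1}=\frac{\alpha_n\circ G-v}{G'}\ \text{ on }U,\qquad\alpha_{n+1}=\beta\ \text{ outside }U .$$
The two formulas agree near $\partial U$, and $\alpha_{n+1}=\alpha$ near $\KK$. So $\alpha_{n+1}$ is a quasiconformal vector field, and $\bar\partial\alpha_{n+1}=G^*\bar\partial\alpha_n$ on $U$. The norms $\|\bar\partial\alpha_n\|_\infty$ do not increase, and the sequences $\alpha_n$ and $\bar\partial\alpha_n$ are eventually constant at almost every point. The limit $\alpha'$ equals $\alpha$ on $\KK$. Its derivative $\bar\partial\alpha'$ vanishes on $\KK$, and elsewhere it is obtained by pulling back $\bar\partial\beta$ from $\C\setminus U$. Hence $N_L(\alpha)\le C\eta'$, and this is at most $\frac12$ if $\eta$ is small.
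\end{proof}

\begin{proof}[Proof of Theorem \ref{contraction}]
For $t\in[0,1]$ let $H_t$ be the quasiconformal map with coefficient $t\mu_H$ which fixes $0$ and $1$. The maps $H_t\circ G_k\circ H_t^{-1}$, $k\ge1$, form a $B'$-tower, where $B'$ depends only on $B$ and $K$. The vector field $\alpha_t=(\partial_tH_t)\circ H_t^{-1}$ is quasiconformal, with
$$\bar\partial\alpha_t=\left(\frac{\mu_H}{1-t^2|\mu_H|^2}\cdot\frac{\partial H_t}{\overline{\partial H_t}}\right)\circ H_t^{-1},$$
see \cite[Chapter V]{Ah}. This coefficient is bounded in terms of $K$ and is admissible for the deformed tower. By Lemma \ref{half}, $N_k(\alpha_t)\le C\lambda^k$. Let $a<x<b$ be points of $I_k$. We apply \eqref{cauchy}, after rescaling $[H_t(a),H_t(b)]$ to $[-1,1]$, and obtain
$$\left|\frac{d}{dt}\ \frac{H_t(x)-H_t(a)}{H_t(b)-H_t(a)}\right|\le C\,N_k(\alpha_t)\le C\lambda^k .$$
Integration over $t$ gives the theorem, since $H_0=\id$ and $H_1$ differs from $H$ by an affine map.
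\end{proof}

\section{Convergence}

Let $f$ and $\tilde f$ be infinitely renormalizable $C^r$ multimodal maps of the same type, with $r>5$. Let $h$ be the conjugacy.

\begin{proof}[Proof of Theorem \ref{conj}]
A fixed $C^r$ change of coordinate has distortion $O(|I^n_i|)=O(\lambda^n)$ on $I^n_i$. So we may assume that both maps are normalized as in $\S~\ref{approx}$. Let $g^{(n)}$ and $\tilde g^{(n)}$ be the chains which Proposition \ref{model} gives for $f$ and $\tilde f$. Let $\pi_n$ and $\tilde\pi_n$ be the corresponding conjugacies, defined on $I^n_0$ and $h(I^n_0)$. Their distortion is at most $C\lambda^n$.

\smallskip\noindent
Step 1: the central interval. Fix a large $n_0$ and put $g=g^{(n_0)}$. For $n\ge n_0$ let $Y_n=\pi_{n_0}(I^n_0)$. This is a periodic interval of $g$. For large $n$ let $\mathbf g_n$ be the polynomial-like extension of its return map given by Lemma \ref{tower}. The map $\mathbf g_n$ is itself the return map of a solenoidal chain: cut the cycle at its critical intervals, and enlarge the intermediate discs slightly, as in the proof of Proposition \ref{model}.

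The homeomorphisms
$$\pi_n\circ\pi_{n_0}^{-1}\quad\text{and}\quad\tilde\pi_n\circ h\circ\pi_{n_0}^{-1}$$
conjugate $\mathbf g_n|Y_n$ to the return maps of $g^{(n)}$ and $\tilde g^{(n)}$, and they come from conjugacies between the chains. The moduli of all three return maps are bounded below independently of $n$. By Proposition \ref{hyb}, the two homeomorphisms extend to symmetric $K$-quasiconformal maps $H$ and $\tilde H$, with $K$ independent of $n$. Their Beltrami coefficients vanish on $\KK(\mathbf g_n)$ and are $\mathbf g_n$-invariant on the $|Y_n|/K$-neighborhood of this set.

By Lemma \ref{tower} and Theorem \ref{real}(i) there is $l$, independent of $n$, such that $(\mathbf g_{n+l+kl})_{k\ge0}$ is a $B$-tower for which $\mu_H$ and $\mu_{\tilde H}$ are admissible at level $0$. Theorem \ref{contraction} gives
$$\Delta(H|Y_{2n})+\Delta(\tilde H|Y_{2n})\le C\lambda^n .$$
On $I^{2n}_0$ we have
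$$h=\tilde\pi_n^{-1}\circ\tilde H\circ H^{-1}\circ\pi_n .$$
Hence $\Delta(h|I^{2n}_0)\le C\lambda^n$. After a change of $\lambda$ we get $\Delta(h|I^n_0)\le C\lambda^n$ for all large $n$. The same argument applies at the other critical points in $\Lambda_f$. So this estimate holds on every critical interval.

\smallskip\noindent
Step 2: the other intervals. Let $t\ge0$ be the first time at which $f^t(I^n_i)$ is a critical interval. By Proposition \ref{epstein} and Theorem \ref{real}(ii), the rescaled diffeomorphism $f^t|I^n_i$ is bounded in $C^2$ and has derivative $\asymp1$. Therefore
$$\Delta(f^t|I^{2n}_i)\le C\,\frac{|I^{2n}_i|}{|I^n_i|}\le C\lambda^n .$$
The same holds for $\tilde f$. On $I^{2n}_i$ we have $h=\tilde f^{-t}\circ h\circ f^t$. So Step 1 gives $\Delta(h|I^{2n}_i)\le C\lambda^n$, and the theorem follows after one more change of $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
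Let $h_n$ be the map $h|I^n_0$, rescaled to a homeomorphism of $[-1,1]$. By Theorem \ref{conj}, $|h_n-\id|_0\le C\lambda^n$. Moreover $h_n\circ R^nf=R^n\tilde f\circ h_n$. By Proposition \ref{epstein} both sequences of renormalizations are bounded in $C^r$, and this property is not affected by the initial change of coordinate. Hence
$$|R^nf-R^n\tilde f|_0\le C\lambda^n .$$
The interpolation inequality $|u|_{r'}\le C|u|_0^{1-r'/r}|u|_r^{r'/r}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dim}]
Let $\beta<1$. By Theorem \ref{conj} and \eqref{holder}, for large $n$ both $h$ and $h^{-1}$ are H\"older continuous with exponent $\beta$ on each interval of the $n^{th}$ cycles. These intervals cover the attractors. So each of the two dimensions is at most $1/\beta$ times the other.
\end{proof}

\begin{rem}
The condition $r>5$ is used only to obtain $s>4$ in Lemma \ref{koebe}. The exponent $4$ comes from the Koebe function and makes no use of the dynamics. We do not know the least smoothness for which Theorem \ref{main} holds.
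\end{rem}

\end{document}
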